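# Degree-Bounded Edge Connectivity via Simultaneous Contractions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of finding a $k$-edge-connected spanning subgraph that respects a degree bound $b(v)$ at every vertex $v$. We give a polynomial-time algorithm that, whenever the bounds can be met fractionally, returns a $k$-edge-connected subgraph exceeding each bound by at most an absolute constant. The best previous guarantee was degree $\min\{b(v)+3k,\ 2b(v)+2\}$, and an error independent of $k$ was known only at the price of losing connectivity. We reduce to half-integral instances and round these along Eulerian orientations. The orientations are computed by repeated simultaneous contractions, together with a lower bound for graphs that admit no further contraction. The analysis also uses the recent strong thin tree theorem.

## 1 Introduction

In the *Degree-Bounded $k$-Edge-Connected Spanning Subgraph* problem, the input is an undirected multigraph $G=(V,E)$, an integer $k\ge1$, and a bound $b(v)$ for each vertex. The goal is a $k$-edge-connected spanning subgraph ($k$-ECSS) in which every vertex $v$ has degree at most $b(v)$. Each edge may be used once. The natural relaxation is

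$$x\in[0,1]^E,\qquad x(\delta(S))\ge k\quad(\emptyset\ne S\subsetneq V),\qquad x(\delta(v))\le b(v)\quad(v\in V).\tag{1}$$

For $k=2$ and $b\equiv2$ the problem is Hamiltonicity, so an efficient algorithm must be allowed to exceed the bounds. For $k=1$, Fürer and Raghavachari [4] exceed them by only one.

For general $k$, Lau, Naor, Salavatipour and Singh [12] obtained degree $2b(v)+3$, which Louis and Vishnoi [15] lowered to $2b(v)+2$. Lau and Singh [13] obtained $b(v)+6k+3$. The best guarantee so far, due to Lau and Zhou [14], is $\min\{b(v)+3k,\ 2b(v)+2\}$. For bounds close to $k$, all these results allow the degrees to double.

Kumar and Swamy [11] achieve degree $b(v)+2$, but their subgraph is only $(k-2)$-edge-connected for even $k$ and $(k-3)$-edge-connected for odd $k$. To our knowledge, it has been open whether full connectivity can be combined with an additive error independent of $k$.

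**Our result.** We answer this question in the affirmative.

**Theorem 1.** *There are an absolute constant $C$ and a deterministic polynomial-time algorithm that, whenever (1) is feasible, returns a $k$-ECSS $H$ with $\deg_H(v)\le b(v)+C$ for all $v$.*

In particular, the smallest possible maximum degree of a $k$-ECSS can be approximated within an additive constant, even when $k$ is part of the input. Theorem 1 follows by applying the next theorem to a solution of (1).

**Theorem 2.** *Let $x\in[0,1]^E$ be rational, with $x(\delta(S))\ge k$ for all $\emptyset\ne S\subsetneq V$. A $k$-ECSS $H$ with $|\deg_H(v)-x(\delta(v))|\le C$ for all $v$ can be computed in polynomial time.*

If $x$ minimizes $x(E)$ over (1), then $H$ also has at most $(1+C/k)\,x(E)$ edges, because $x(E)\ge k|V|/2$. Taking $x\equiv k/r$ shows that every $r$-regular $r$-edge-connected graph has, for each $k\le r$, a $k$-ECSS with all degrees between $k$ and $k+C$.

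Our constant is large, so the earlier bounds remain better for small $k$. Also, [12–15] approximate arbitrary edge costs within a factor of two, whereas we give no guarantee for general costs.

**Further related work.** For spanning trees, Goemans [7] combined optimal cost with additive degree error two, and Singh and Lau [21] reduced the error to one. Chan, Fung, Lau and Yung [3] treat complete graphs with metric costs. The result of Kumar and Swamy improves on work of Hershkowitz, Klein and Zenklusen [9], who use contraction within iterative relaxation and lose a constant amount of connectivity.

The algorithms of [12–15] also handle non-uniform connectivity requirements. In that setting the relaxation has an additive gap proportional to the largest requirement [13], so uniformity is essential for Theorem 2.

**Organization of the rest of the paper.** Section 2 gives notation, the results we cite, and an outline. Section 3 reduces Theorem 2 to structured instances. Section 4 presents the tools for these instances, and Section 5 combines them. Section 6 lists remaining questions. Deferred proofs are in Appendices A–D.

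## 2 Technical overview

### 2.1 Preliminaries

Graphs have no loops and at least two vertices. For a weight vector $w\ge0$ on the edges, write $d_w(S)=w(\delta(S))$. We call $w$ *$\lambda$-connected* if $d_w(S)\ge\lambda$ for all $\emptyset\ne S\subsetneq V$.

Edge sets are identified with their incidence vectors, and integral weight vectors with multigraphs. For example, $F+R/2$ adds one half to the weight $F_e$ of each $e\in R$. An orientation is *Eulerian* if in-degree equals out-degree at every vertex.

Linear programs with cut constraints are solved by the ellipsoid method, which returns a vertex [8]. We use three further results.

**Fact 1** (uncrossing; see [10]). *Let $w$ be $\lambda$-connected with $\lambda>0$, and fix a vertex $r$. Call $S\subseteq V\setminus\{r\}$ tight if $d_w(S)=\lambda$. There is a laminar family of tight sets whose cuts, as vectors on the support of $w$, span the cuts of all tight sets.*

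Recall that a laminar family of nonempty subsets of an $m$-element set has fewer than $2m$ members.

**Fact 2** (Nash-Williams [19]; algorithm by Gabow [5]). *Given a $2K$-edge-connected multigraph $w$, one can find in polynomial time a partition $M$ of its odd-degree vertices into pairs such that $d_M(S)\le d_w(S)-2K$ for all $\emptyset\neq S\subsetneq V$. The pairs need not be edges.*

**Fact 3** (strong thin trees [20]). *There is an absolute constant $\theta$ such that, given a $\kappa$-edge-connected multigraph $w$, a deterministic polynomial-time algorithm finds a spanning tree $T$ with $d_T(S)\le\theta\,d_w(S)/\kappa$ for all $S$.*

We take $\theta$ to be a positive integer and put
$$\gamma=30000\,\theta .$$
We prove Theorem 2 with $C=11\gamma$. Fact 3 comes from a recent preprint. Substituting the thin trees of Asadpour et al. [1] gives, independently of that preprint, a randomized algorithm with additive error $O(\log|V|/\log\log|V|)$.

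### 2.2 Algorithmic template and the previous additive $O(k)$ guarantee

Earlier algorithms repeatedly solve the relaxation. They round up an edge of large value, or drop the degree constraint of a vertex with few fractional edges. The following example shows why this can cost $\Omega(k)$.

Let $k\ge3$ be odd. Take a path $u,t_1,\dots,t_{k+1},v$ in which consecutive vertices are joined by $(k-1)/2$ parallel edges of value one. Join each $t_i$ to both $u$ and $v$ by an edge of value $1/2$. With $b\equiv k$, this is a vertex of (1).

Every fractional edge meets $u$ or $v$, and rounding them all up exceeds these two bounds by $(k+1)/2$. However, attaching $t_1,t_2,\dots$ alternately to $v$ and $u$ is feasible and exceeds no bound. We generalize this alternation.

### 2.3 Highlights of our approach

**Preprocessing.** As in Goemans [7], the fractional edges of a vertex solution are sparse enough for each edge to be charged to just one endpoint, its *owner*. Rounding one binary digit at a time, as in discrepancy theory [17], then leaves only half-integral instances.

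**Orienting and repairing.** We take an Eulerian orientation of the half-integral edges, and round up those that leave their owner. A cut can then fall short only if some owner inside it has rounded more of its crossing edges down than up. If this excess is bounded for every owner, a flow argument repairs all cuts with a bounded number of additional edges per owner.

To bound the excess, each owner roughly alternates along an order of its edges. The order comes from a thin tree of a well-connected *background*, meaning a part of the solution that is not being rounded.

**Method of simultaneous contractions.** Initially there may be no well-connected integral background, so we must create one while keeping the alternation. Here we contract many pieces at once, as in the method that Garg, Hommelsheim and Megow [6] introduced for matching augmentation. They contract many pieces of a partial solution at once, repeat this, and account for the pieces only on average. When contraction does not pay, its failure yields a stronger lower bound.

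We contract all well-connected pieces of the edges selected so far, and impose connectivity only on the contracted graph.

**Improved lower bound.** Once nothing more can be contracted, the nodes meet $\Omega(k)$ undecided edges on average, although a particular node may meet none. Connectivity therefore uses only an $O(1/k)$ fraction of the degrees of freedom. Relaxing the alternation slightly, in the manner of Beck and Fiala [2], frees that fraction.

### 2.4 Important definitions

**Definition 1** (ownership, load). An *ownership* of a set of edges names one endpoint of each edge its *owner* and the other its *foot*, so that every vertex is the foot of at most two edges. The *load* of $v$ under a weight vector is the total weight of the edges that $v$ owns.

**Definition 2** (structured instance, drift). A *structured instance* $(y,K)$ consists of an integer $K\ge1$ and a $K$-connected vector $y\in\frac12\mathbb Z_{\ge0}^E$, together with an ownership covering all non-integral edges of $y$. These are its *half edges*.

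A *rounding* of $y$ moves some half edges up or down by $1/2$. Its *drift* is the largest absolute change in the load of a vertex. Running times for structured instances are measured in $|E|+y(E)$.

**Definition 3** (closed part). A *closed part* of $(y,K)$ is a pair $(R,N)$, where $R$ is a set of half edges and $N$ is a multiset of auxiliary edges, such that:

1. every vertex has even degree in $R\cup N$;
2. every vertex meets at most $38$ edges of $N$;
3. $d_N(S)\le 2d_y(S)-2K$ for all $\emptyset\ne S\subsetneq V$.

The multigraph $2y$ has the same odd-degree vertices as the set of half edges. Hence all half edges, together with the pairing that Fact 2 gives for $2y$, form a closed part.

### 2.5 Algorithm overview

- **Step 1.** Reduce to a sequence of structured instances.
- **Step 2.** Split the half edges of such an instance into two well-connected parts.
- **Step 3.** Round the first part, using the second as background, so that the integral part becomes well connected.
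- **Step 4.** Round the remaining half edges, using the integral part as background.

## 3 Preprocessing

Let $\mathsf{ALG}$ be an algorithm that returns an integral $K$-connected rounding of any structured instance $(y,K)$.

> **Algorithm 1:** $\mathsf{Reduce}(x,k)$
>
> 1. Replace $x$ by a vertex of the polytope of $k$-connected vectors in $[0,1]^E$ that have the same degrees as $x$.
> 2. Choose an ownership of the fractional edges.
> 3. Put $J=\lceil\log_2|E|\rceil$, and round every $x_e$ up to a multiple of $2^{-J}$.
> 4. For $j=J,\dots,1$, set $x\leftarrow 2^{1-j}\,\mathsf{ALG}(2^{j-1}x,\ 2^{j-1}k)$.
> 5. Return $H=(V,\{e:x_e=1\})$.

The next two lemmas are proved in Appendix A.

**Lemma 1.** *The ownership in line 2 exists and can be found in polynomial time.*

**Lemma 2.** *If $\mathsf{ALG}$ runs in polynomial time and has drift at most $\Delta$, then $\mathsf{Reduce}$ runs in polynomial time and returns a $k$-ECSS with $|\deg_H(v)-x(\delta(v))|\le2\Delta+3$ for all $v$.*

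Theorem 2 therefore follows from the next statement, which we prove in Section 5.

**Theorem 3.** *Every structured instance $(y,K)$ has an integral $K$-connected rounding of drift at most $5\gamma$, and one can be computed in polynomial time.*

## 4 Algorithm for structured instances

### 4.1 Computing a special orientation

Fix $\lambda>0$ and an integral weight vector $w_0$. Call a vertex set *solid* if it is a singleton, or if $w_0$ induces a $(\lambda/4)$-connected graph on it. The union of two intersecting solid sets is solid. Hence the maximal solid sets, which we call *pieces*, partition $V$. They can be found by repeatedly splitting along cuts of weight less than $\lambda/4$.

The following lemma is our lower bound. The edge count in its proof goes back to Mader [18].

**Lemma 3.** *Suppose that contracting all pieces of $w_0$ simultaneously leaves $m\ge2$ nodes. If $0\le w_1\le1$ and $w_0+w_1$ is $\lambda$-connected in the contracted graph, then $w_1$ has more than $\lambda m/4$ nonzero entries.*

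*Proof.* No set of two or more nodes induces a $(\lambda/4)$-connected graph under $w_0$, since the union of the corresponding pieces would then be solid. So we can split the contracted graph into single nodes by $m-1$ successive cuts, each of $w_0$-weight less than $\lambda/4$. Its total $w_0$-weight is thus less than $\lambda m/4$.

Every node has degree at least $\lambda$ under $w_0+w_1$, so the total $(w_0+w_1)$-weight is at least $\lambda m/2$. The claim follows from $w_1\le1$. ∎

In Appendix B we use Lemma 3 to prove our main tool.

**Lemma 4** (special orientation). *Let $F$ be an integral weight vector, $R$ a set of owned edges, and $N$ a multiset of auxiliary edges. Suppose that all degrees in $R\cup N$ are even, and that $F+R/2$ is $\lambda$-connected for some $\lambda\ge64$. Fix a reference orientation of $R\cup N$. For each vertex, fix a linear order of the edges of $R$ that it owns.*

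*In polynomial time, one can find an Eulerian orientation of $R\cup N$ and a set $P\subseteq R$ with at most $35$ edges per owner, such that the following hold. Here $R^+$ and $R^-$ are the edges of $R$ that agree and disagree with the reference orientation, respectively.*

1. *Both $F+(R^+\cup P)$ and $F+(R^-\cup P)$ are $(\lambda/4)$-connected.*
2. *For every vertex $v$ and every interval $I$ of its order, the numbers of edges of $I$ leaving and entering $v$ differ by at most $300(1+|I|/\lambda)$.*

### 4.2 From orientations to roundings

Let $(R,N)$ be a closed part of $(y,K)$, and fix an Eulerian orientation of $R\cup N$. Let $A\subseteq R$ consist of the edges directed from owner to foot. The *induced rounding* is
$$z=y-R/2+A .$$
For $v\in S$, let $p_v(S)$ and $q_v(S)$ count the edges of $\delta(S)$ owned by $v$ that lie in $A$ and in $R\setminus A$, respectively.

**Lemma 5.** *The induced rounding has drift at most $20$, and for all $\emptyset\ne S\subsetneq V$,*
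$$d_z(S)+\sum_{v\in S}\bigl(q_v(S)-p_v(S)\bigr)\ge K .$$

*Proof.* Apart from the edges of $R$ that it owns, a vertex meets at most $2+38$ edges of $R\cup N$. So the numbers of its owned edges that leave and enter it differ by at most $40$. This bounds the drift by $20$.

An edge of $R\cap\delta(S)$ enters $S$ exactly when it lies in $A$ and has its owner outside $S$, or lies in $R\setminus A$ and has its owner inside $S$. The number of entering edges of $R$ is therefore
$$\rho=d_A(S)+\sum_{v\in S}\bigl(q_v(S)-p_v(S)\bigr).$$
Exactly half of the edges of $R\cup N$ across the cut enter $S$. Hence $\rho\ge(d_R(S)-d_N(S))/2$. The left side of the claimed inequality equals
$$d_y(S)-\tfrac12 d_R(S)+\rho\ \ge\ d_y(S)-\tfrac12 d_N(S)\ \ge\ K .\qquad∎$$

The next lemma is proved in Appendix C. It adapts an argument of Lovász [16] for deleting arcs that enter a vertex of a rooted digraph.

**Lemma 6** (repair). *Suppose that for all $\emptyset\ne S\subsetneq V$,*
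$$d_z(S)+\sum_{v\in S}\min\{\gamma,\ q_v(S)\}\ge K .\tag{2}$$
*Then one can find in polynomial time a set $Q\subseteq R\setminus A$, with at most $2\gamma$ edges per owner, such that $z+Q$ is $K$-connected.*

### 4.3 Rounding a closed part

Appendix D combines Lemmas 4–6 with Fact 3 to obtain the following.

**Lemma 7.** *Let $K\ge4800$, and let $(R,N)$ be a closed part of $(y,K)$. Suppose that $y-R/2$ is $(K/32)$-connected and that $\lfloor y\rfloor+R/2$ is $(K/8)$-connected.*

*Then one can find in polynomial time a $K$-connected rounding $y'$ that changes exactly the edges of $R$ and has drift at most $2\gamma+55$. Moreover, $\lfloor y'\rfloor$ is $(K/32)$-connected.*

## 5 $\mathsf{ALG}$ has bounded drift

*Proof of Theorem 3.* Let $F=\lfloor y\rfloor$, and let $R_0$ be the set of half edges. Let $M$ be the pairing that Fact 2 gives for $2y$. Then $(R_0,M)$ is a closed part.

**Small $K$.** Suppose that $K<4800$, so that $\gamma\ge K$. Take any Eulerian orientation of $R_0\cup M$, and let $z$ be its induced rounding.

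If some $v\in S$ has $q_v(S)\ge\gamma$, then (2) holds for $S$ immediately. Otherwise it follows from Lemma 5. Lemma 6 now gives an integral $K$-connected rounding of drift at most $2\gamma+20$.

From now on, assume that $K\ge4800$.

**Splitting the half edges.** Apply Lemma 4 to $F$, $R_0$ and $M$, with $\lambda=K$, arbitrary orders, and an *Eulerian* reference orientation. We obtain $R^+$, $R^-$ and $P$. Let $M^+\subseteq M$ be the pairs that agree with the reference orientation.

Both orientations are Eulerian. At each vertex, the reversed edges thus include equally many that used to enter and that used to leave. It follows that all degrees in $R^+\cup M^+$ are even.

Put $y_1=y+P/2$. This rounding has drift at most $18$.

**Rounding the first part.** Let $R=R^+\setminus P$. Let $N$ consist of $M^+$ and one copy of each edge of $R^+\cap P$. We check that $(R,N)$ is a closed part of $(y_1,K)$.

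The degrees in $R\cup N$ are those of $R^+\cup M^+$, so they are even. A vertex meets at most $1+35+2=38$ edges of $N$. Finally,
$$d_N(S)\le d_M(S)+d_P(S)\le 2d_y(S)-2K+d_P(S)=2d_{y_1}(S)-2K .$$

Moreover, coordinate-wise,
$$y_1-R/2\ \ge\ \tfrac12\bigl(F+(R^-\cup P)\bigr),\qquad \lfloor y_1\rfloor+R/2\ \ge\ \tfrac12\bigl(F+(R^+\cup P)\bigr).$$
Both right sides are $(K/8)$-connected by Lemma 4(1). So Lemma 7 applies. It gives a $K$-connected rounding $y_2$ of $y_1$ such that $\lfloor y_2\rfloor$ is $(K/32)$-connected.

**Rounding the rest.** Let $R'$ be the set of all half edges of $y_2$, and let $M'$ be the pairing that Fact 2 gives for $2y_2$. Then $(R',M')$ is a closed part of $(y_2,K)$.

We have $y_2-R'/2=\lfloor y_2\rfloor$ and $\lfloor y_2\rfloor+R'/2=y_2$, so Lemma 7 applies again. It gives an integral $K$-connected rounding.

The total drift is at most $18+2(2\gamma+55)\le5\gamma$. ∎

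By Lemma 2, Theorem 2 holds with $C=11\gamma\ge10\gamma+3$. Theorem 1 follows.

## 6 Conclusion

A fractional $k$-edge-connected subgraph can be rounded with no loss of connectivity, while changing every degree by at most an absolute constant. In particular, the dependence on $k$ in the earlier additive guarantees is unnecessary for uniform requirements.

Two questions remain. The first is whether the same degree guarantee can be combined with a constant-factor approximation for arbitrary edge costs. Our repairs may raise the same expensive edge at every binary digit, so the present analysis does not give this.

The second is the true value of $C$, which we have not optimized. Fact 3 is used only to order the vertices so that each cut within a constant factor of the minimum consists of boundedly many intervals. A direct construction of such an order would make the constant explicit.

# Appendix

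## A Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* Let $E_f$ be the set of fractional edges of the vertex $x$. Consider the matrix of the degree constraints and the tight cut constraints. Its columns indexed by $E_f$ are linearly independent.

By Fact 1, the rows restricted to these columns are spanned by the cuts of a laminar family $\mathcal L$. We may include all singletons in $\mathcal L$, which covers the degree constraints.

Fix $U\subseteq V$, and keep only the columns of fractional edges with both endpoints in $U$. The row of $S\in\mathcal L$ now depends only on $S\cap U$. These traces form a laminar family on $U$, so the rank is less than $2|U|$. Hence $U$ spans at most $2|U|$ fractional edges.

By Hall's theorem, each fractional edge can be assigned to one of its endpoints so that every vertex receives at most two edges. A matching computation finds such an assignment. Let the assigned endpoint be the foot. ∎

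*Proof of Lemma 2.* Line 1 changes no degree. Line 3 preserves $k$-connectivity and changes each load by at most $|E|2^{-J}\le1$.

At the start of iteration $j$, the vector $x\in[0,1]^E$ is $k$-connected and its entries are multiples of $2^{-j}$. So $(2^{j-1}x,2^{j-1}k)$ is a structured instance, of total weight at most $|E|^2$.

Rounding this instance keeps every entry in $[0,2^{j-1}]$ and leaves the integral entries unchanged. After the iteration, $x$ is therefore a $k$-connected vector in $[0,1]^E$ whose entries are multiples of $2^{1-j}$. Each load has changed by at most $2^{1-j}\Delta$.

The final vector is integral. Each load has changed by at most $1+2\Delta$ in total. The only other edges at $v$ whose value can change are the at most two edges with foot $v$, and each of them changes by at most one. ∎

## B Computing a special orientation (proof of Lemma 4)

### B.1 The algorithm

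We describe a fractional orientation by a vector $s\in[-1,1]^{R\cup N}$. The value $1$ stands for the reference direction and $-1$ for its reverse. An edge is *open* if $|s_e|<1$.

Let $\varepsilon_{v,e}=1$ if the reference orientation directs $e$ away from $v$, and $\varepsilon_{v,e}=-1$ if it directs $e$ towards $v$. For a set $X$ of edges at $v$, put
$$s_v(X)=\sum_{e\in X}\varepsilon_{v,e}\,s_e .$$

Let $L=2\lfloor\lambda/2\rfloor$, so that $\lambda/2\le L\le\lambda$. Divide the order of each vertex into consecutive *segments* of length $L$, followed by at most one shorter segment of even length and at most one leftover edge.

For $\sigma\in\{1,-1\}$, define
$$w^\sigma=F+P+\sum_{e\in R\setminus P}\frac{1+\sigma s_e}{2}\,\chi^e,\qquad w_0^\sigma=F+P+\{e\in R\setminus P:\ s_e=\sigma\}.$$
Then $w_0^\sigma$ is integral. The difference $w^\sigma-w_0^\sigma$ has entries in $[0,1]$, and its support is the set of open edges of $R\setminus P$.

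Start with $s=0$ and $P=\emptyset$. While some edge is open, perform the following steps.

1. For every vertex that owns fewer than $36$ open edges of $R$, add these edges to $P$.
2. For each $\sigma$, compute the pieces of $w_0^\sigma$ and contract them simultaneously.
3. Keep the non-open edges fixed. Replace $s$ by a vertex of the polytope given by $-1\le s\le1$ and the following constraints.
   - **(B1)** For every $v$, we have $s_v(X)=0$, where $X$ is the set of all edges of $R\cup N$ at $v$.
   - **(B2)** For every $v$, we have $s_v(X)=0$ for each even-length prefix $X$ of a segment of $v$ that contains at least $36$ open edges at the start of the iteration.
   - **(B3)** For each $\sigma$, the vector $w^\sigma$ is $\lambda$-connected in the corresponding contracted graph.

The vector $s=0$ satisfies these constraints initially. Between iterations, constraints of type (B2) can only disappear, pieces can only merge, and enlarging $P$ can only increase $w^\sigma$. So the previous $s$ is always feasible.

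Each owner contributes at most $35$ edges to $P$.

### B.2 Every iteration makes progress

Suppose that an iteration starts with $t\ge1$ open edges, and that all of them are still open at the new vertex $s$. We show that the tight constraints (B1)–(B3), restricted to these edges, have rank less than $t$. This contradicts the choice of $s$ as a vertex.

Let $a$ be the number of open edges in $R\setminus P$, and let $a_v$ be the number of them owned by $v$.

**The constraints (B3).** Fix $\sigma$, and let $m$ be the number of nodes in its contracted graph. If $m=1$, there are no constraints. Otherwise Lemma 3 gives $m<4a/\lambda$.

All open edges of $R\setminus P$ lie in the support of $w^\sigma$, and the other open edges do not occur in (B3). By Fact 1, the tight constraints for $\sigma$ have rank less than $2m$. The two values of $\sigma$ together thus contribute rank at most $16a/\lambda$.

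**The constraints (B1) and (B2).** Fix $v$. Call a segment of $v$ *active* if it contains at least $36$ open edges. Partition the edges at $v$ into the following *blocks*:

- the shortest constrained prefix of each active segment;
- the differences between consecutive constrained prefixes of each active segment;
- one *remainder*, consisting of all edges at $v$ outside the active segments.

The constraints at $v$ are equivalent to $s_v(X)=0$ for every block $X$.

Every block has even size. No block contains exactly one open edge, because its other edges would contribute an odd integer to $s_v(X)$, which the open edge could not cancel.

Let $n_v$ be the number of open edges at $v$, and let $r_v$ be the number of blocks containing an open edge. Then $r_v\le n_v/2$. We claim the stronger bound
$$r_v\le\frac{n_v}{2}-\frac{16\,a_v}{\lambda}.\tag{3}$$

This is clear if $a_v=0$. Otherwise step 1 ensures that $n_v\ge a_v\ge36$. Let $h$ be the number of active segments, and let $n'$ be the number of open edges in the remainder. The first block of each active segment has at least $36$ open edges, so
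$$\frac{n_v}{2}-r_v\ \ge\ 17h+\frac{n'}{2}-1 .$$

- If $h\ge1$, then $n_v\le h\lambda+n'$. The right side is at least $16h+n'/2\ge16n_v/\lambda$.
- If $h=0$, then $n'=n_v$. The right side is at least $n_v/4\ge16n_v/\lambda$.

This proves (3).

The rows of all blocks at all vertices sum to zero, since every edge occurs once with each sign. The nonzero rows are therefore linearly dependent. As $\sum_v n_v=2t$, their rank is at most
$$\sum_v r_v-1\ \le\ t-\frac{16a}{\lambda}-1 .$$

Adding the contribution of (B3) gives total rank at most $t-1$, the desired contradiction. So the algorithm stops after at most $|R|+|N|$ iterations.

### B.3 The output

At the end, $s\in\{1,-1\}^{R\cup N}$. By (B1), it describes an Eulerian orientation.

For each $\sigma$, we now have $w^\sigma=w_0^\sigma$. By (B3), this vector is $\lambda$-connected after its pieces are contracted. Lemma 3 with $w_1=0$ shows that there is only one piece. This proves property 1.

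For property 2, consider an even-length prefix $X$ of a segment of $v$. At the first moment when $X$ has fewer than $36$ open edges, we still have $s_v(X)=0$. Afterwards at most $35$ of its entries change, each by at most two. So $|s_v(X)|\le70$ at the end.

Every prefix of a segment therefore has absolute value at most $71$, and every interval within a segment has absolute value at most $142$. An interval $I$ of the order of $v$ meets at most $|I|/L+2$ segments and at most one leftover edge. Hence
$$|s_v(I)|\le142\Bigl(\frac{2|I|}{\lambda}+2\Bigr)+1\le300\Bigl(1+\frac{|I|}{\lambda}\Bigr).\qquad∎$$

## C Repair (proof of Lemma 6)

Fix a root $r\in V$. We build a directed network on $V$ together with a copy $v'$ of each $v\in V$. It has the following arcs.

- Each edge $e=uw$ gives arcs $u\to w$ and $w\to u$, both of capacity $z_e$.
- Each edge of $R\setminus A$ with owner $v$ and foot $w$ gives an arc $w\to v'$ of capacity one.
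- Each $v\in V$ gives an arc $v'\to v$ of capacity $\gamma$.

Consider a cut whose sink side meets $V$ in a nonempty set $S\subseteq V\setminus\{r\}$. For $v\in S$, the copy $v'$ contributes $q_v(S)$ to the capacity if it lies on the sink side, and $\gamma$ otherwise. By (2), the cut has capacity at least $K$. We maintain this property while deleting arcs.

First delete all arcs entering $r'$. Then process the vertices $v\in V\setminus\{r\}$ one at a time. Compute a half-integral flow of value $K$ from $r$ to $v$. It exists because all capacities are half-integral. At most $\gamma$ units pass through $v'$, so at most $2\gamma$ arcs entering $v'$ carry flow. Delete all other arcs entering $v'$.

To see that the property survives a deletion at $v'$, consider a cut as above.

- If its sink side contains $v$, the flow just computed still crosses it. So its capacity is still at least $K$.
- Otherwise, move $v'$ to the source side. This does not increase the capacity, since the only arc leaving $v'$ goes to $v$. The resulting cut contains no arc deleted in this step, so its capacity is still at least $K$.

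The second case also covers the deletion at $r'$.

Let $Q$ be the set of edges of $R\setminus A$ whose arcs survive. It has at most $2\gamma$ edges per owner. For nonempty $S\subseteq V\setminus\{r\}$, the cut with sink side $S\cup\{v':v\in S\}$ has capacity at most $d_z(S)+d_Q(S)$. Hence $z+Q$ is $K$-connected. ∎

## D Rounding a closed part (proof of Lemma 7)

**Ordering the edges.** Let $w=y-R/2$ be the background. The multigraph $2w$ is $\lceil K/16\rceil$-edge-connected. Fact 3 gives a spanning tree $T$ with
$$d_T(S)\le32\,\theta\,d_w(S)/K\qquad\text{for all }S .$$

List the vertices in a depth-first preorder of $T$. A walk around $T$ uses each edge twice and visits the vertices in this order. So at most $2d_T(S)$ consecutive pairs of the list are separated by $S$. Consequently,
$$d_w(S)<K\quad\Longrightarrow\quad V\setminus S\text{ is a union of at most }33\theta\text{ disjoint intervals of the list}.\tag{4}$$

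Each vertex orders the edges of $R$ that it owns by the positions of their feet, breaking ties arbitrarily.

**Choosing the orientation.** Apply Lemma 4 with these orders, $F=\lfloor y\rfloor$ and $\lambda=K/8$. In the reference orientation, direct each edge of $R$ from owner to foot, and direct $N$ arbitrarily.

We obtain an Eulerian orientation and a set $P$. In the notation of Section 4.2, $A=R^+$, and the induced rounding is $z=w+A$.

**Verifying (2).** There is nothing to prove for a set $S$ with $d_z(S)\ge K$. So assume that $d_z(S)<K$. Then $d_w(S)<K$, and (4) applies.

Fix $v\in S$, and write $p=p_v(S)$ and $q=q_v(S)$. We have $p\le d_z(S)<K$. The $p+q$ edges of $R\cap\delta(S)$ owned by $v$ are those whose foot lies outside $S$. By (4), they form at most $33\theta$ disjoint intervals in the order of $v$.

Suppose that $D=q-p$ is positive. Lemma 4(2) and $K\ge4800$ give
$$D\ \le\ 9900\,\theta+\frac{2400\,(2p+D)}{K}\ \le\ 9900\,\theta+4800+\frac D2 .$$
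So $D\le19800\,\theta+9600\le\gamma$.

Thus $\min\{\gamma,q_v(S)\}\ge q_v(S)-p_v(S)$ for every $v\in S$. Inequality (2) now follows from Lemma 5.

**The rounding.** Let $Q$ be the set given by Lemma 6, and put
$$y'=w+(A\cup P\cup Q).$$
This rounding changes exactly the edges of $R$. It is $K$-connected because $y'\ge z+Q$. Its drift is at most $20+35+2\gamma$.

Finally, $\lfloor y'\rfloor\ge\lfloor y\rfloor+(R^+\cup P)$, and the right side is $(K/32)$-connected by Lemma 4(1). ∎
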